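# Zeros of polynomials in L-functions off the critical line and Hejhal's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakamura and Pańkowski showed that a non-monomial polynomial in an L-function has $\asymp T$ zeros of height at most $T$ in each fixed strip inside $1/2<\sigma<1$. For polynomials in several L-functions, with Dirichlet series as coefficients, we count asymptotically the zeros with real part greater than $1/2+1/G$, for $G$ as large as $\log T/(\log\log\log T)^{31}$. The linear case proves a conjecture of Hejhal in its full range. We also improve the known error terms in fixed strips.

## 1. Introduction

Let $N_F(\sigma,T)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $F$ with $\beta>\sigma$ and $T<\gamma\le 2T$. We write $\log_k$ for the $k$-fold iterated logarithm.

### Known results

**Fixed strips.** Nakamura and Pańkowski [NP] obtained the order of magnitude $T$ for non-monomial polynomials in one L-function. Asymptotic formulas $cT$ for a strip $\sigma<\beta\le\sigma'$ go back to Borchsenius and Jessen [BJ]. The best error terms I know are:

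- $O(T\log_2T/(\log T)^{\sigma/2})$ for $\zeta(s)-a$, by Lamzouri, Lester and Radziwiłł [LLR];
- $O(T/(\log T)^{\sigma/(4J+2)+o(1)})$ for Epstein zeta functions that combine $J$ L-functions, by Lamzouri [La]. For $J=2$, Lee obtained the exponent $\sigma/2$ (see [La]).

**Near the critical line.** Let $F$ be a real linear combination of $J\ge2$ Euler products with a common functional equation. Bombieri and Hejhal [BH] conjectured that the number of zeros off the line has order $T\log T/\sqrt{\log_2T}$. For $J=2$, with $\kappa_j$ as in (H2) below, Hejhal [He] conjectured that
$$N_F\Big(\frac12+\frac1G,T\Big)\sim\frac{\sqrt{\kappa_1+\kappa_2}}{8\pi^{3/2}}\frac{TG}{\sqrt{\log G}},\qquad(\log T)^{\varepsilon}\le G\le\frac{\log T}{(\log_2T)^{1+\varepsilon}}.\tag{1}$$
He proved that this is the right order of magnitude for almost all coefficients.

Lamzouri and Lee [LL] proved the asymptotic formula for every $J$ when $\log_2T\le G\le(\log T)^\theta$. Their exponent satisfies $\theta<1/(12J+7+16J\sqrt{3\max\kappa_j})$, and their relative error is $O((\log G)^{-1/4})$. Special cases, also for restricted powers of $\log T$, are in [HL, Le]. For nonlinear polynomials, the upper bound $O(TG\log_2T)$ is proved under general hypotheses in [DWZ].

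### New results

Let $L_1,\dots,L_J$ belong to the Selberg class. Write $\log L_j(s)=\sum b_j(n)n^{-s}$, where $n$ runs over prime powers. We assume:

- **(H1)** $b_j(n)\ll1$.
- **(H2)** $\sum_{p\le x}b_j(p)\overline{b_k(p)}/p=\delta_{jk}\kappa_j\log_2x+c_{jk}+O(1/\log x)$, with $\kappa_j>0$.
- **(H3)** $N_{L_j}(\sigma,T)\ll T^{1-c_0(\sigma-1/2)}(\log T)^B$ uniformly for $\sigma\ge1/2$, for some $c_0>0$ and $B\ge1$.

These hold unconditionally, with $B=1$, for distinct members of the following list: $\zeta$ [S1], primitive Dirichlet L-functions [Fu], and L-functions of holomorphic Hecke cusp forms of level one [Lu].

Let $A\subset\mathbb Z_{\ge0}^J$ be finite with $|A|\ge2$, and put
$$F(s)=\sum_{m\in A}a_m(s)L_1(s)^{m_1}\cdots L_J(s)^{m_J}.$$
The coefficients $a_m(s)=\sum\alpha_m(n)n^{-s}$ are nonzero Dirichlet series satisfying the following, for some $0<\delta<1/4$.

- **(H4)** We have $\sum|\alpha_m(n)|^2n^{-1+2\delta}<\infty$. Each $a_m$ continues to $\sigma\ge1/2-\delta$ with finitely many poles and polynomial growth, and $\int_T^{2T}|a_m(1/2-\delta+it)|^2dt\ll T$ for large $T$.

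Any polynomial in $\zeta(2s)$ and in Dirichlet series that converge absolutely somewhere left of $1/2$ satisfies (H4). This is because each moment of $\zeta$ is bounded on lines close to $\sigma=1$ [Ti, Ch. 7].

Let $g=(g_1,\dots,g_J)$ have independent, circularly symmetric complex Gaussian coordinates with $\mathbb E|g_j|^2=\kappa_j$. Put
$$K=\frac1{4\pi}\,\mathbb E\max_{m\in A}m\cdot\operatorname{Re}g.$$
Up to normalisation this is a Gaussian mean width of the Newton polytope of $F$. It is positive because $|A|\ge2$.

**Theorem 1.** Assume (H1)–(H4). There are constants $G_0,C_0$ with the following property. Let $T$ be large and
$$G_0\le G\le\frac{\log T}{(\log_3T)^{31}}.$$
If $B>1$, assume also that $G\le\log T/(C_0\log_2T)$. Then
$$N_F\Big(\frac12+\frac1G,T\Big)=K\frac{TG}{\sqrt{\log G}}\left(1+O\left(\frac{\log_2G}{\log G}+(\log_3T)^{15}\sqrt{\frac G{\log T}}\right)\right).$$

For a linear combination of two L-functions, $K=\sqrt{\kappa_1+\kappa_2}/(8\pi^{3/2})$. Hence **Hejhal's conjecture (1) holds for all nonzero coefficients, throughout its range.**

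**Corollary 2.** If (H1)–(H4) hold with $B=1$, then
$$N_F\Big(\frac12,T\Big)\gg\frac{T\log T}{\sqrt{\log_2T}\,(\log_3T)^{31}},\qquad\sum_{\substack{\beta>1/2\\T<\gamma\le2T}}\Big(\beta-\frac12\Big)=2KT\sqrt{\log_2T}+O\big(T(\log_3T)^{31}\big).$$

The first estimate is the lower bound in the Bombieri–Hejhal conjecture, up to a power of $\log_3T$. The second extends a formula of Selberg for $a$-points [S2].

**Theorem 3.** Suppose that either

(a) (H1)–(H3) hold and the $a_m$ are constants, or

(b) $F$ is a non-monomial polynomial in $\zeta(s),\zeta(2s),\dots,\zeta(Js)$ with constant coefficients.

Then for each fixed $1/2<\sigma<1$ there is a constant $c_F(\sigma)$ such that
$$N_F(\sigma,T)=c_F(\sigma)T+O\left(\frac{T(\log_2T)^{18}}{(\log T)^{\sigma}}\right).$$

This doubles the exponent in [LLR] and removes the dependence on $J$ from the exponent in [La].

**Examples.** The following cases are unconditional. Theorem 1 applies to the Davenport–Heilbronn function, and to $q^{-s}\zeta(s,a/q)$ for $q\ge3$ and $(a,q)=1$.

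Both theorems apply to the Euler–Zagier function $\zeta_q(s,\dots,s)$, $q\ge2$, studied in [NP] and, for $q=2$, in [MOW]. It is the coefficient of $w^q$ in $\exp\sum_k(-1)^{k-1}\zeta(ks)w^k/k$, so it has degree $q$ in $\zeta(s)$. As $s\to+\infty$, its constant term tends to the coefficient of $w^q$ in $(1+w)e^{-w}$, which is nonzero. Hence $K=q/(8\pi^{3/2})$.

**Scope.** Like Hejhal, we assume the Ramanujan bound (H1), whereas [LL] needs only an averaged form. We do not treat every hybridly universal function or every general Dirichlet series allowed in [NP]. We do not prove the upper bound in the Bombieri–Hejhal conjecture.

**Method.** As in [BJ, LLR, LL], we compare the mean of $\log|F|$ with a random model. We also use Selberg's explicit formula [S1] and a splitting of the primes as in [RS]. There are two further ingredients.

1. Smoothing the vector $(\log L_j)$ does not change the average of $\log|F|$, except in a thin tube around a complex hypersurface.
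2. Very small values of $F$ are controlled by a Calderón–Zygmund stopping time over all distances from the critical line.

## 2. Notation and the main proposition

Throughout,
$$\sigma=\tfrac12+\eta,\qquad G=1/\eta,\qquad V=\log G,\qquad\psi=\eta\log T,\qquad\nu=1+\max_{m\in A}(m_1+\dots+m_J).$$
Positive constants $c,C$ may depend on $F$ and may change from line to line. We put $\langle\xi,z\rangle=\operatorname{Re}\sum\bar\xi_jz_j$.

The symbols $\mathbb E_T,\mathbb P_T$ refer to $t$ uniform in $[T,2T]$. Let the $X(p)$ be independent and uniform on the unit circle, and extend $X$ completely multiplicatively. For a Dirichlet series $D(s)=\sum d(n)n^{-s}$, put $D(s,X)=\sum d(n)X(n)n^{-s}$. Its law depends only on $\operatorname{Re}s$.

We use two standard facts. If $D_p$ is a mean-zero function of $X(p)$ with $|D_p|\le d_p$, then Hoeffding's inequality gives
$$\Big\|\sum D_p\Big\|_k\ll\Big(k\sum d_p^2\Big)^{1/2}\qquad(k\ge1).\tag{2}$$
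If $D$ is a Dirichlet polynomial of length $x$ and $k$ is a positive integer with $x^k\le T$, then the mean value theorem gives
$$\mathbb E_T|D(\sigma+it)|^{2k}\ll\mathbb E|D(\sigma,X)|^{2k}.\tag{3}$$

Put $Z=(\log L_j)_j$, $a=(a_m)_m$ and $\Xi=(Z,a)$. Logarithms are continued horizontally from the right. In Theorem 3(b) take $Z_j(s)=\log\zeta(js)$.

For $(z,a)\in\mathbb C^J\times\mathbb C^A$ define
$$f=\sum_ma_me^{m\cdot z},\quad h(z)=\max_m m\cdot\operatorname{Re}z,\quad H=h(z)+\log(1+\|a\|_1),\quad W=H-\log|f|\ge0.$$
Thus $F=f(\Xi)$. Put $M(\sigma)=\mathbb E\log|f(\Xi(\sigma,X))|$. Since $|f|+|\nabla f|\ll e^H$,
$$H\text{ and }e^{-W}\text{ are }O(1)\text{-Lipschitz, and }H-\min(W,\lambda)\text{ is }O(e^\lambda)\text{-Lipschitz.}\tag{4}$$

We treat two cases together.

**Case I (for Theorem 1).** Let $\Lambda=(\log_3T)^3$. The range of $\eta$ is given by $\eta\le\eta_0$ and $\psi\ge\Lambda^{10}$, together with $\psi\ge\frac13C_0\log_2T$ if $B>1$. The small constant $\eta_0$ is chosen in Lemma 8. Put
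$$\psi_*=\min(\psi,e^{\Lambda/(2\nu)}),\qquad r=\Lambda^4\psi_*^{-1/2},\qquad\mathcal E=\frac{\Lambda^8}{\psi\sqrt V}+e^{-c\sqrt\Lambda}.$$

**Case II (for Theorem 3).** Let $\Lambda=(\log_2T)^3$. The range of $\eta$ is a fixed interval $[\eta_1,\eta_0]\subset(0,1/2)$, on which constants may depend. Put
$$r=\Lambda^4(\log T)^{-\sigma},\qquad\mathcal E=\Lambda^8(\log T)^{-2\sigma}+e^{-c\sqrt\Lambda}.$$
Here $a$ is constant. We drop it from $\Xi$, regard $f,H,W$ as functions of $z$, and omit every step that approximates or perturbs $a$.

In both cases $e^{-\Lambda/(4\nu)}\le r\le1/\Lambda$ and $r^2V^{-1/2}\ll\mathcal E=o(1)$. Also $\mathcal E$ decreases as $\eta$ increases. We call a quantity *negligible* if it is $O(e^{-c\sqrt\Lambda})$. Multiplication by fixed powers of $\Lambda$ or $\log_2T$ preserves this property.

**Proposition 4.** Fix $d>0$. If $\eta$ is in range and $\eta\le\eta_0-d$, then
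$$\mathbb E_T\log|F(\sigma+it)|=M(\sigma)+O(\Lambda^2\mathcal E).$$

Sections 3–5 prove this.

## 3. Small values in the random model

For $a\in(\mathbb C^*)^A$ put
$$\mu_a(z)=\max_m|a_me^{m\cdot z}|,\qquad\Gamma(a)=1+\max_m\big|\log|a_m|\big|.$$
Then $e^H\ll e^{2\Gamma(a)}\mu_a$. Let $E_a(\rho)$ be the set of points within distance $\rho$ of some $z'$ with $|f(z',a)|\le\rho^\nu\mu_a(z')$.

**Lemma 5.** The following hold uniformly in $a$ and in sufficiently small $\rho$.

(i) $E_a(\rho)$ meets each unit cube in measure $O(\rho^2)$.

(ii) $E_a(\rho)$ lies within distance $O(1)$ of a union of $O(1)$ real hyperplanes.

(iii) The integral of $\big|\log|f|-\log\mu_a\big|$ over each unit cube is $O(1)$.

*Proof.* By translating $z$ and rescaling $a$, we may move any given point to $0$ and assume $\max|a_m|=1$.

Suppose $|f(0,a)|\le\rho^\nu$. The polynomial $p(w)=\sum a_mw^m$ has degree less than $\nu$. By equivalence of norms, there is a unit vector $e$ with $|p(\mathbf1+e)|\gg1$. The roots $u_i$ of $u\mapsto p(\mathbf1+ue)$ therefore satisfy
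$$\prod_i\frac{|u_i|}{|1-u_i|}\ll\rho^\nu.$$
If all $|u_i|\ge\rho$, the product is at least $(\rho/2)^{\nu-1}$, which is impossible for small $\rho$. So $f$ has a zero within $O(\rho)$ of $0$. Thus $E_a(\rho)$ lies within $O(\rho)$ of the zero set of $f$.

With the same normalisation, the subharmonic function $\log|f|$ is at most $O(1)$ on each fixed ball. It is at least $-O(1)$ somewhere in the unit ball. By Jensen's formula, its Riesz mass on each fixed ball is $O(1)$.

By Lelong's lower bound for the area of an analytic set, each ball of radius $\rho/2$ centred at a zero has mass $\gg\rho^{2J-2}$. A $\rho$-separated set of zeros in a fixed ball thus has $O(\rho^{2-2J})$ points. This proves (i).

For (ii), if $|f|\le\mu_a/2$ then two terms of $f$ have comparable modulus. So the point is within $O(1)$ of a hyperplane $|a_me^{m\cdot z}|=|a_{m'}e^{m'\cdot z}|$.

Part (iii) follows from (i) and $|f|\le|A|\mu_a$. ∎

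Let $Z_p$ be the contribution of the powers of $p$ to $Z(\sigma,X)$. For $y\ge1$ put
$$Z_{>y}=\sum_{p>y}Z_p,\qquad v(y)=1+\log^+\frac G{\log 2y}.$$
Then $|Z_p|\ll p^{-\sigma}$ and $\sum_{p>y}p^{-2\sigma}\ll v(y)$.

**Lemma 6.** Let $\eta$ be bounded away from $1/2$, and put $v=v(y)$. Then $Z_{>y}$ has a density that is
$$\ll y^{C\eta}v^{-J}e^{-c|z|^2/v},$$
where $C$ depends only on $J$. In the setting of Theorem 3(b), this holds for $y=1$ and $\eta\in[\eta_1,\eta_0]$.

*Proof.* A real variable $R$ with $|R|\le1$ satisfies $|\mathbb Ee^{iR}|\le e^{-c\operatorname{Var}R}$. This applies to $\langle\xi,Z_p\rangle$ when
$$p>x:=\max\big(y,x_0,(C|\xi|)^{1/\sigma}\big),$$
where $x_0$ is a large constant. The variance is at least $\frac12|\sum_j\bar\xi_jb_j(p)|^2p^{-2\sigma}$. Applying (H2) on $(x,x^2]$, $(x^2,x^4]$, and so on, gives
$$\sum_{p>x}\operatorname{Var}\langle\xi,Z_p\rangle\gg|\xi|^2\sum_{k\ge2}x^{-2^k\eta}\gg|\xi|^2x^{-4\eta}v(x).$$
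If $x=\max(y,x_0)$, this is $\gg|\xi|^2y^{-4\eta}v$. Otherwise it is $\gg|\xi|^cv$, because $v\ll v(x)\log x$ and $2-4\eta/\sigma\gg1$. Hence the characteristic function $\phi$ of $Z_{>y}/\sqrt v$ satisfies
$$|\phi(\xi)|\le\exp\big(-c\min(y^{-4\eta}|\xi|^2,|\xi|^c)\big).\tag{5}$$

By Fourier inversion, the density $q$ of this vector and its gradient are bounded by some $Q$ with $1\le Q\ll y^{C\eta}$. So $q\ge q(z)/2$ on the ball of radius $q(z)/(2Q)\le1$ about $z$. By (2), that ball has probability $\ll e^{-c|z|^2}$. Therefore $(q(z)/Q)^{2J+1}\ll e^{-c|z|^2}$, which gives the claim.

In Theorem 3(b) we have
$$\langle\xi,Z_p\rangle=\operatorname{Re}\sum_ne_nX(p)^np^{-n\sigma},\qquad e_n=\sum_{j\mid n,\ j\le J}\frac jn\bar\xi_j.$$
Here $e_n\ll|\xi|$ and $\max_{n\le J}|e_n|\asymp|\xi|$. So the supremum and the standard deviation of this variable are both $\asymp\max_{n\le J}|e_n|p^{-n\sigma}$.

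For large $|\xi|$, choose $x$ so that $\max_{n\le J}|e_n|x^{-n\sigma}$ is a small constant. Then $x\gg|\xi|^{1/J}$, and the primes in $(x,2x]$ give $|\phi(\xi)|\le e^{-c|\xi|^c}$. The proof concludes as before. ∎

Now sum over the unit cubes near the hyperplanes in Lemma 5. Whenever $(z_0,a)$ is independent of $Z_{>y}$, we obtain
$$\mathbb P\big(z_0+Z_{>y}\in E_a(\rho)\big)\ll y^{C\eta}\rho^2v(y)^{-1/2}.\tag{6}$$

Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $a_m^y(s)=\sum\alpha_m(n)\chi(n/y)n^{-s}$. Then $a^y(\sigma,X)$ is independent of $Z_{>y}$, and (H4) gives
$$\|a(\sigma,X)-a^y(\sigma,X)\|_2\ll y^{-\delta}.\tag{7}$$

**Lemma 7.** Uniformly for large $y$ and $1/2\le\sigma\le1$,
$$\mathbb P\big(\Gamma(a^y(\sigma,X))>\lambda\big)\ll e^{-c\sqrt\lambda}.$$

*Proof.* At a fixed large real $s_0$ the first nonzero term dominates, so $|a_m^y(s_0,X)|\gg1$ for all $X$. Let $Q$ be $2$ plus the maximum of $|a_m^y(s,X)|$ on the disc $|s-s_0|\le s_0-1/2+\delta/2$. By (H4) and Cauchy's formula, $\mathbb EQ^2\ll1$.

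On the concentric disc of radius $s_0-1/2+\delta/4$, Jensen's formula and the Borel–Carathéodory theorem give
$$\log|a_m^y(s,X)|=\sum_{i\le n}\log|s-s_i|+O(\log Q),\qquad n\ll\log Q,$$
with bounded $s_i$. So the $L^k$ norm of this function on a fixed short vertical segment through $\sigma$ is $O(k\log Q)$. The law of $a_m^y(s,X)$ is constant along that segment. Hence
$$\big\|\log|a_m^y(\sigma,X)|\big\|_k\ll k\|\log Q\|_k\ll k^2.$$
Apply Markov's inequality with $k=c\sqrt\lambda$. ∎

Let $\mathcal D$ be the closed polydisc about $0$ with radius $r$ in the $z$-coordinates and radius $e^{-\Lambda}$ in the $a$-coordinates. Put
$$\mathcal B_j=\{W\ge\Lambda\}+j\mathcal D.$$

**Lemma 8.**

(i) In Case I, if $\eta_0$ is small, then $\mathbb P(W(\Xi(\sigma,X))>\lambda)\ll e^{-c\sqrt\lambda}$ for all $0<\eta\le\eta_0$. In Case II this probability is $\ll e^{-c\lambda}$.

(ii) For fixed $j$ and $\eta$ in range, $\mathbb P(\Xi(\sigma,X)\in\mathcal B_j)\ll\mathcal E$.

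*Proof.* In Case II the two events imply $Z\in E_a(Ce^{-\lambda/\nu})$ and $Z\in E_a(Cr)$ respectively. Apply (6) with $y=1$. Now consider Case I.

(i) Take $y=e^{2\lambda/\delta}$. By (7) and Lemma 7, outside probability $O(e^{-c\sqrt\lambda})$ we have $|a-a^y|\le e^{-\lambda}$ and $\Gamma(a^y)\le\lambda/4$. Then $W>\lambda$ and (4) imply
$$|f(Z,a^y)|\ll e^{-\lambda/2}\mu_{a^y}(Z).$$
By (6), this has probability $\ll y^{C\eta}e^{-\lambda/\nu}$. For small $\eta_0$, that is at most $e^{-\lambda/(2\nu)}$.

(ii) If $G<\Lambda^2$, then $r=\Lambda^4e^{-\Lambda/(4\nu)}$. By (4), $W\gg\Lambda$ on $\mathcal B_j$, and (i) applies.

If $G\ge\Lambda^2$, take $y=e^{3\Lambda/\delta}$. Outside a negligible event, $|a-a^y|\le e^{-\Lambda}$ and $\Gamma(a^y)\le\Lambda/4$. If also $\Xi\in\mathcal B_j$, then (4) gives a point $z'$ with
$$|z'-Z|\ll r,\qquad|f(z',a^y)|\ll e^{-\Lambda/2}\mu_{a^y}(z').$$
Since $r^\nu\ge e^{-\Lambda/4}$, we get $Z\in E_{a^y}(Cr)$. Here $y^{C\eta}\ll1$ and $v(y)\gg V$, so (6) finishes the proof. ∎

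## 4. Comparison with the model

For $\eta$ in range define $x$ and $y$ by
$$x^\eta=\psi^2e^{6\Lambda},\qquad y=e^{3\Lambda/\delta}.$$
Both are $T^{o(1)}$. Put
$$P_j(s)=\sum_{n\le x^2}\frac{b_j(n)}{n^s}\min\Big(1,\frac{\log(x^2/n)}{\log x}\Big),\qquad\Pi=(P,a^y),$$
and
$$\operatorname{Err}(t)=\sup_{\sigma'\ge\sigma}|\Xi(\sigma'+it)-\Pi(\sigma'+it)|.$$

**Lemma 9.** We have
$$\int_{T/2}^{3T}\operatorname{Err}(t)\,dt\ll Te^{-3\Lambda},\qquad\mathbb E|\Xi(\sigma,X)-\Pi(\sigma,X)|\ll e^{-3\Lambda}.$$

*Proof.* The second bound follows from (7) and $\sum_{n>x}|b_j(n)|^2n^{-2\sigma}\ll x^{-\eta}$.

For the first bound, start with $a_m$. If $\operatorname{Re}s\ge2$, use absolute convergence. Otherwise write $a_m^y(s)$ as the Mellin integral of $a_m(s+w)\tilde\chi(w)y^w$. Move the part $|\operatorname{Im}w|\le T/4$ to the line $\operatorname{Re}(s+w)=1/2-\delta$. This gives
$$|a_m(s)-a_m^y(s)|\ll y^{-\delta}\int_{|u|\le T/4}\frac{|a_m(1/2-\delta+it+iu)|}{1+u^2}\,du+\frac1T,$$
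which suffices by (H4).

In Theorem 3(b), absolute convergence gives $|Z_j-P_j|\ll x^{-\eta}$ for $j\ge2$.

For $L_j$ we use Selberg's explicit formula. It is obtained by moving the contour to the left in
$$P_j'(s)=\frac1{2\pi i}\int_{(2)}\frac{L_j'}{L_j}(s+w)\frac{x^{2w}-x^w}{w^2\log x}\,dw.$$
With $\varrho$ running over all zeros and poles, counted with multiplicity, it gives
$$|Z_j'(s)-P_j'(s)|\le\sum_\varrho\frac{|x^{2(\varrho-s)}-x^{\varrho-s}|}{|\varrho-s|^2\log x}.$$
It is enough to integrate this over $\operatorname{Re}s\ge\sigma$ and $T/2\le t\le3T$. The terms with $\operatorname{Im}\varrho\notin[T/4,4T]$ contribute $O(x^2\log T)$.

For any other zero $\varrho=\beta+i\gamma$, substitute $w=(s-\varrho)\log x$. Its contribution is at most
$$\frac1{\log x}\iint_{\operatorname{Re}w\ge(\sigma-\beta)\log x}\frac{|e^{-2w}-e^{-w}|}{|w|^2}\,d^2w\ll\frac{x^{\beta-\sigma}+x^{2(\beta-\sigma)}}{\log x}.$$
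The $O(T\log T)$ zeros with $\beta\le1/2+\eta/2$ therefore contribute $\ll T\psi x^{-\eta/2}=Te^{-3\Lambda}$.

For the rest, use (H3), partial summation and $x^2\le T^{c_0/2}$. They contribute
$$\ll T\psi(\log T)^{B-1}e^{-c_0\psi/4}\ll Te^{-3\Lambda},$$
provided $C_0$ is large. ∎

Let $Y$ be a random vector with independent coordinates, independent of $t$ and $X$. Each coordinate is the average of $\lceil\Lambda^2\rceil$ independent uniform points of the corresponding disc in $\mathcal D$. Thus $Y\in\mathcal D$, and $e^{i\theta}Y$ has the same law as $Y$.

**Lemma 10.** The laws of $\Pi(\sigma+it)+Y$ and $\Pi(\sigma,X)+Y$ differ by $O(e^{-\Lambda})$ in total variation.

*Proof.* A coordinate of $Y$ of radius $\rho_i$ has characteristic function at most
$$\min\Big(1,\frac{C\Lambda^2}{\rho_i|\xi_i|}\Big)^{\Lambda^2}$$
in modulus. So the characteristic function of $Y$ has $L^1$ norm at most $e^{O(\Lambda)-\Lambda^2}$ outside the box $|\xi_i|\le eC\Lambda^2/\rho_i$. The box has volume $e^{O(\Lambda)}$.

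We claim that on this box the characteristic functions of $\Pi(\sigma+it)$ and $\Pi(\sigma,X)$ differ by $O(e^{-\Lambda^2})$. Granting this, the two smoothed densities differ pointwise by at most $e^{O(\Lambda)-\Lambda^2}$. By (3), both laws have second moment $O(\log_2T)$. Integrating over the ball of radius $e^\Lambda$, and using Chebyshev's inequality outside it, proves the lemma.

To prove the claim, we write $\langle\xi,\Pi\rangle=R_1+R_2$. Here $R_i$ is the real part of a Dirichlet polynomial of length $x_i$, whose coefficients have absolute sum at most $x_i^2$. We also choose even integers $k_i\ge\Lambda^2$ such that
$$x_i^{k_i}\le T^{1/100},\qquad\|R_i(X)\|_{2k_i}\le k_i/10.\tag{8}$$

*Case I.* Take $k_1=2\lceil e^{C_1\Lambda}\rceil$ and $x_1=T^{1/(100k_1)}$. Let $R_1$ contain the $a^y$ terms and the terms $n\le x_1$ of $P$. Bounding $a^y$ trivially and using (2) gives $\|R_1\|_{2k_1}\le e^{C\Lambda}\sqrt{k_1}$, with $C$ independent of $C_1$. So (8) holds for $i=1$ when $C_1$ is large.

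Take $x_2=x^2$ and $k_2=2\lceil\psi_*/\Lambda^2\rceil$. Since $v(x_1)\ll\Lambda$, (2) gives
$$\|R_2\|_{2k_2}\ll\Lambda^2r^{-1}\sqrt{k_2\Lambda}\ll k_2\Lambda^{-1/2}.$$
Since $(\log\psi)/\psi\le(\log\psi_*)/\psi_*$, we also have
$$\frac{k_2\log x_2}{\log T}\ll\frac{\psi_*(\Lambda+\log\psi)}{\Lambda^2\psi}\ll\frac1\Lambda.$$

*Case II.* Omit $R_1$, and take $x_2=x^2$ and $k_2=2\lceil\log T/\Lambda^2\rceil$. The first condition in (8) holds because $\log x\ll\Lambda$. Bound the primes $p\le k_2$ trivially and the others by (2). This gives $\|P(\sigma,X)\|_{2k_2}\ll k_2^{1-\sigma}$, so
$$\|R_2\|_{2k_2}\ll\Lambda^{2\sigma-2}k_2=o(k_2).$$

Now put $S_i=\sum_{l<k_i}(\sqrt{-1}\,R_i)^l/l!$ and $q_i=R_i^{k_i}/k_i!$. Taylor's theorem gives
$$|e^{i(R_1+R_2)}-S_1S_2|\le q_1+q_2+q_1q_2.$$
Both $S_1S_2$ and the right side are combinations of $(n/n')^{it}$ with $n,n'\le T^{1/50}$. Their coefficients have absolute sum $O(T^{1/10})$. So their $t$-means equal their model means up to $O(T^{-1/2})$. Finally, (8) gives $\|q_i(X)\|_2\le(e/10)^{k_i}\le e^{-\Lambda^2}$. The claim follows. ∎

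Put $U=H-\min(W,\Lambda)$.

**Lemma 11.** For $\eta$ in range,
$$\mathbb P_T\big(\Xi(\sigma+it)\in\mathcal B_1\big)\ll\mathcal E,\qquad\mathbb E_TU(\Xi(\sigma+it))=M(\sigma)+O(\Lambda\mathcal E).$$

*Proof.* By Lemma 9, $\Xi-\Pi\in\mathcal D$ outside a negligible event, both for $t$ and in the model. Adding or subtracting an element of $\mathcal D$ takes $\mathcal B_j$ into $\mathcal B_{j+1}$. Lemmas 8 and 10 therefore show that, for fixed $j$, each of
$$\Xi(\sigma+it),\qquad\Pi(\sigma+it),\qquad\Pi(\sigma,X)$$
lies in $\mathcal B_j$ with probability $O(\mathcal E)$.

If $\omega\notin\mathcal B_1$, then $f\ne0$ and $U=\log|f|$ on $\omega+\mathcal D$. So $u\mapsto U(\omega+uY)$ is harmonic on $|u|\le1$. Rotation invariance gives
$$\mathbb E_YU(\omega+Y)=U(\omega).$$
For arbitrary $\omega$, the two sides differ by $O(\Lambda)$. Hence adding $Y$ to $\Pi$ changes the mean of $U$ by $O(\Lambda\mathcal E)$, both for $t$ and in the model.

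The remaining errors are negligible.

- The two means of $U(\Pi+Y)$ agree up to a negligible error, by Lemma 10, the Cauchy–Schwarz inequality and $|U(\omega)|\ll\Lambda+|\omega|$.
- Replacing $\Pi$ by $\Xi$ costs $O(e^{-2\Lambda})$, by (4) and Lemma 9.
- The difference $\mathbb EU(\Xi(\sigma,X))-M(\sigma)=\mathbb E(W-\Lambda)_+$ is negligible, by Lemma 8(i). ∎

In particular $F\not\equiv0$, since otherwise $W=\infty$ for every $t$.

## 5. Removing the truncation

Write $W_\tau(t)=W(\Xi(\sigma+\tau+it))$, and define $H_\tau$ in the same way. Since $\log|f|=U-(W-\Lambda)_+$, Proposition 4 follows from Lemma 11 and the next lemma.

**Lemma 12.** Under the hypotheses of Proposition 4, $\mathbb E_T(W_0-\Lambda)_+\ll\Lambda^2\mathcal E$.

*Proof.* **Step 1: a Poisson inequality.** For $t\in[T,2T]$ and $0<\tau\ll1$, put
$$\mathcal P_\tau\varphi(t)=\int_{|u|\le T/2}\frac{\tau\,\varphi(t+u)}{\pi(\tau^2+u^2)}\,du.$$
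The kernel has mass $1-O(1/T)$.

Let $s_i$ be the poles of $F$ in $\operatorname{Re}s\ge1/2$, with multiplicity. Choose $q(s)=c(s+1)^{-n}\prod(s-s_i)$ so that $|qF|\le1$ in this half-plane. Then $\log|qF|$ is at most its Poisson integral from the line $\operatorname{Re}s=\sigma$. Truncating that integral only increases it.

On the region concerned, $\log|q|$ differs by $O(1)$ from a constant of size $O(\log T)$. Hence
$$\log|F(\sigma+\tau+it)|\le\mathcal P_\tau\big(\log|F(\sigma+i\,\cdot)|\big)(t)+O(1).$$
Equivalently, $\mathcal P_\tau W_0\le W_\tau+\mathcal P_\tau H_0-H_\tau+O(1)$.

Replace $\Xi$ by $\Pi$ in the two terms involving $H$, and use $0\le\log(1+w)\le\Lambda+e^{-\Lambda}w$ for $w\ge0$. We obtain
$$\mathcal P_\tau W_0\le W_\tau+O\big(\Lambda+\Delta_\tau+\varphi+\mathcal P_\tau\varphi\big),\tag{9}$$
where
$$\Delta_\tau(t)=\int_{\mathbb R}\frac{\tau\,|P(\sigma+it+iu)-P(\sigma+\tau+it)|}{\pi(\tau^2+u^2)}\,du$$
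and
$$\varphi(t)=\big(\operatorname{Err}(t)+e^{-\Lambda}\|a^y(\sigma+it)\|_1\big)\mathbf1_{[T/2,3T]}(t).$$
By Lemma 9 and (3), $\int\varphi\ll Te^{-\Lambda}$.

**Step 2: the size of $\Delta_\tau$.** For $w=|u|+\tau$, Chebyshev's estimates give
$$\sum_pp^{-2\sigma}\min(1,w\log p)^2\ll\log(1+w/\eta)\le(1+|u|/\tau)\log(1+\tau/\eta).$$
Take $k=2\lceil\Lambda\rceil$, so that $x^k\le T$ by (8). By (2), (3) and Minkowski's inequality,
$$(\mathbb E_T\Delta_\tau^k)^{1/k}\ll\sqrt{\Lambda\log(1+\tau/\eta)}.\tag{10}$$

Call $\tau$ a *scale* if $\tau=T2^{-n}\le d$ for an integer $n$. Then $\eta+\tau$ is in range. Put
$$\ell_\tau=\begin{cases}\Lambda,&\tau\le\eta e^\Lambda,\\ \Lambda\log_2T,&\tau>\eta e^\Lambda.\end{cases}$$
By (10), $\mathbb P_T(\Delta_\tau>C\ell_\tau)\le e^{-k}\min(1,\tau/\eta)$. The sum of this over all scales is negligible.

**Step 3: exceptional sets.** Let $\mathcal X\subset[T,2T]$ be the set where at least one of the following holds:

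- $\varphi$ or its Hardy–Littlewood maximal function exceeds $1$;
- $\Delta_\tau>C\ell_\tau$ at some scale;
- $W_\tau\ge\Lambda$ at some scale $\tau>\eta e^\Lambda/2$.

The first event is negligible by the weak $(1,1)$ inequality, and the second by Step 2. The third occurs only in Case I and involves $O(\log_2T)$ scales. At each of them, Lemma 11 applied at $\eta+\tau$ gives a negligible bound. Thus $\mathbb P_T(\mathcal X)$ is negligible.

Let $\mathcal Y$ be the set where $W_\tau\ge\Lambda$ at some scale $\tau\le\eta e^\Lambda/2$. There are $O(\Lambda)$ such scales above $\tau_1=\eta e^{-2\Lambda}$. Each contributes probability $O(\mathcal E)$, by Lemma 11.

For all $\tau\le\tau_1$ simultaneously,
$$|\Xi(\sigma+\tau+it)-\Xi(\sigma+it)|\le2\operatorname{Err}(t)+\int_0^{\tau_1}|\Pi'(\sigma+u+it)|\,du.$$
By (3), $\mathbb E_T|\Pi'|^2\ll\eta^{-2}$, so the right side has mean $O(e^{-2\Lambda})$. Outside a negligible set it is at most $e^{-\Lambda}$, and then $W_\tau\ge\Lambda$ forces $\Xi(\sigma+it)\in\mathcal B_1$. Therefore
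$$\mathbb P_T(\mathcal Y)\ll\Lambda\mathcal E.$$

**Step 4: the stopping time.** For a scale $\tau$, let $\mathcal A_\tau(t)$ be the average of $W_0$ over the dyadic subinterval of $[T,2T]$ of length $\tau$ containing $t$. Since $W_0\ge0$, we have $\mathcal A_\tau\le2\pi\mathcal P_\tau W_0$.

Let $C_2$ be a large constant. Select the maximal dyadic intervals whose length $\tau$ is a scale and on which $\mathcal A_\tau>C_2\ell_\tau$. They are disjoint. By (9), each lies in $\mathcal X\cup\mathcal Y$, and those with $\tau>\eta e^\Lambda/2$ lie in $\mathcal X$.

Let $\tau_0$ be the largest scale. A selected interval of length $\tau<\tau_0$ has average at most $2C_2\ell_{2\tau}$, by maximality. So these intervals contribute to $\mathbb E_TW_0$ at most
$$O\big(\Lambda\log_2T\,\mathbb P_T(\mathcal X)+\Lambda\,\mathbb P_T(\mathcal Y)\big)\ll\Lambda^2\mathcal E.$$

For the intervals of length $\tau_0$, fix a large constant $b$. On the line $\operatorname{Re}s=\sigma+b$ the first nonzero term of the Dirichlet series of $F$ dominates, so $W_b\ll1$. Since $\tau_0\asymp1$, (9) gives
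$$\mathcal A_{\tau_0}\ll\mathcal P_bW_0\ll\Lambda+\Delta_b+\varphi+\mathcal P_b\varphi.$$
By (10), $(\mathbb E_T\Delta_b^k)^{1/k}\ll\ell_{\tau_0}$. So $(\mathcal A_{\tau_0}-C_2\ell_{\tau_0}/2)_+$ has negligible mean when $C_2$ is large. Twice that mean bounds the contribution of the selected intervals of length $\tau_0$.

Outside the selected intervals, Lebesgue's differentiation theorem gives $W_0\le C_2\Lambda$ almost everywhere. This part contributes at most $C_2\Lambda\,\mathbb P_T(W_0>\Lambda)\ll\Lambda\mathcal E$ to $\mathbb E_T(W_0-\Lambda)_+$. ∎

## 6. The function $M$

**Lemma 13.** Assume (H1), (H2) and (H4). For small $\eta$ and $|\epsilon|\le1$,
$$M(\tfrac12+\eta)-M(\tfrac12+\eta e^\epsilon)=\frac{2\pi K\epsilon}{\sqrt V}\Big(1+O\Big(\frac{\log V}V\Big)\Big)+O(V^{-4}).$$

*Proof.* In this proof put $y=\exp(V^{10})$. Let $\eta'$ be either $\eta$ or $\eta e^\epsilon$, and let $\sigma'=1/2+\eta'$.

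*Freezing the small primes.* Put $S=\sum_{p\le y}Z_p(\sigma)$. The vectors
$$\Xi(\sigma',X)\qquad\text{and}\qquad\big(S+Z_{>y}(\sigma'),\,a^y(\sigma,X)\big)$$
differ in $L^2$ by $O(\eta\log y+y^{-\delta})\ll e^{-V/2}$.

Both satisfy $\mathbb P(W>\lambda)\ll e^{-c\sqrt\lambda}$. For the first this is Lemma 8. For the second it follows from Lemma 7 and (6), since $y^{\eta'}\ll1$. Applying (4) with $\lambda=V/4$ gives
$$M(\sigma')=\mathbb E\log|f(Z_{>y}(\sigma'),\tilde a)|+O(e^{-c\sqrt V}),\qquad\tilde a_m=a_m^y(\sigma,X)e^{m\cdot S}.$$
The vector $\tilde a$ is the same for both values of $\eta'$, and is independent of $Z_{>y}$. By Lemma 7 and (2), $\Gamma=\Gamma(\tilde a)$ satisfies $\mathbb E\Gamma^2\ll\log V$.

*Replacing the large primes by a Gaussian.* By (H2) and partial summation,
$$\sum_{p>y}\frac{b_j(p)\overline{b_k(p)}}{p^{2\sigma'}}=\delta_{jk}\kappa_jw(\eta')+O(V^{-10}),\qquad w(\eta')=\int_{2\eta'\log y}^\infty\frac{e^{-u}}u\,du.$$
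Here
$$w(\eta')=V+O(\log V),\qquad w(\eta)-w(\eta e^\epsilon)=\epsilon\big(1+O(\eta\log y)\big).\tag{11}$$

Write $w=w(\eta')$. For $|\xi|\le V$, expand each factor of the characteristic function of $Z_{>y}/\sqrt w$ to second order. The product is the characteristic function of $g$ times $\exp(O(|\xi|^2V^{-10}))$. For $|\xi|>V$ use (5), noting that $w\asymp v(y)$.

By Fourier inversion the two densities differ by $O(V^{-10})$. Both are $O(e^{-c|z|^2})$ by Lemma 6, so they differ by $O(V^{-5}e^{-c|z|^2/2})$. Lemma 5(iii) shows that the replacement costs $O(V^{-5}\mathbb E(\Gamma+\sqrt V))$. Thus
$$M(\sigma')=\mathbb E\Psi(w(\eta'))+O(V^{-4}),\qquad\Psi(w)=\mathbb E_g\log|f(\sqrt w\,g,\tilde a)|.\tag{12}$$

*Differentiating $\Psi$.* Let $m(z)$ be the exponent attaining the maximum in $h(z)$. It is unique for almost every $z$. Write
$$\log|f(z,\tilde a)|=h(z)+\log|\tilde a_{m(z)}|+R(z).$$
The first term contributes $4\pi K\sqrt w$ to $\Psi$. The second contributes a quantity independent of $w$, since $m(z)$ is invariant under dilation.

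Let $D(z)$ be the distance to the union of the hyperplanes $(m-m')\cdot\operatorname{Re}z=0$, for distinct $m,m'\in A$. If $D(z)\ge2\Gamma+C$, one term of $f$ dominates and $R(z)\ll e^{2\Gamma-D(z)}$. On every unit cube, $\int|R|\ll\Gamma$ by Lemma 5(iii).

The $w$-derivative of the density of $\sqrt w\,g$ is $\ll w^{-J-1}e^{-c|z|^2/w}$. Summing over unit cubes gives
$$\Psi'(w)=\frac{2\pi K}{\sqrt w}+O(\Gamma^2w^{-3/2}).$$
The lemma follows from (11), (12) and $\mathbb E\Gamma^2\ll\log V$. ∎

Let $n_0$ be the index of the first nonzero Dirichlet coefficient of $F$. Apply Littlewood's lemma to $n_0^sF(s)$, with the usual Jensen bound on the horizontal sides [Ti, §§9.4, 9.9]. Uniformly for bounded $\sigma,\sigma'\ge1/2$, it gives
$$\frac{2\pi}T\int_\sigma^{\sigma'}N_F(u,T)\,du=\mathbb E_T\log\left|\frac{F(\sigma+it)}{F(\sigma'+it)}\right|-(\sigma'-\sigma)\log n_0+O\Big(\frac{\log T}T\Big).\tag{13}$$
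Jensen's formula also gives $N_F(1/2,T)\ll T\log T$.

**Lemma 14.** In the setting of Theorem 3, $M$ is differentiable on $(1/2,1)$. For fixed $\sigma$ and small $\epsilon>0$,
$$M(\sigma\pm\epsilon)-M(\sigma)=\pm\epsilon M'(\sigma)+O\big(\epsilon^2\log^3(1/\epsilon)\big).$$

*Proof.* Let $T\to\infty$ in (13) and use Proposition 4. Since $N_F(u,T)$ decreases in $u$, the function $M$ is convex.

Almost surely, $Z(s,X)$ is holomorphic for $\operatorname{Re}s>1/2$. Put $\lambda=\log(1/\epsilon)$ and
$$D=\frac1{2\pi}\int_0^{2\pi}\log|f(Z(\sigma+2\epsilon e^{i\theta},X))|\,d\theta-\log|f(Z(\sigma,X))|.$$
By (2) and Lemma 8(i), $\|D\|_k\ll k$.

We have $D=0$ unless $f(Z(s,X))$ vanishes in $|s-\sigma|\le2\epsilon$. If it does, then either $Z(\sigma,X)\in E_a(2\epsilon\lambda)$, or $|Z'|>\lambda$ somewhere in that disc. The first event has probability $O(\epsilon^2\lambda^2)$ by (6). The second has probability $O(e^{-c\lambda^2})$, by (2) and Cauchy's formula on a fixed circle.

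Hölder's inequality with $k=\lambda$ now gives $\mathbb ED\ll\epsilon^2\lambda^3$. On the other hand, by convexity,
$$\mathbb ED=\frac1{2\pi}\int_0^{2\pi}\big(M(\sigma+2\epsilon\cos\theta)-M(\sigma)\big)\,d\theta\gg M(\sigma+\epsilon)+M(\sigma-\epsilon)-2M(\sigma).$$
So the left and right difference quotients differ by $O(\epsilon\lambda^3)$. Both one-sided derivatives lie between them, and the lemma follows. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Use Case I with $d=\eta_0/2$, and take $G_0$ large. Put
$$\epsilon=\max\big(V^{-1},\Lambda^5\psi^{-1/2}\big)\le1,\qquad\sigma_\pm=\tfrac12+\eta e^{\pm\epsilon}.$$
Proposition 4 applies at $\sigma$ and at $\sigma_\pm$. Each of $\Lambda^2\mathcal E$, $V^{-4}$, $\epsilon\eta$ and $(\log T)/T$ is $O(\epsilon^2V^{-1/2})$. Hence (13) and Lemma 13 give
$$\int_\sigma^{\sigma_\pm}N_F(u,T)\,du=\pm\frac{KT\epsilon}{\sqrt V}\Big(1+O\Big(\epsilon+\frac{\log V}V\Big)\Big).$$
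Divide by $\sigma_\pm-\sigma=\pm\epsilon\eta(1+O(\epsilon))$. By monotonicity, $N_F(\sigma,T)$ lies between the two resulting averages. Since $\Lambda^5=(\log_3T)^{15}$, the theorem follows. ∎

*Proof of Corollary 2.* For the lower bound, take $G=G_1:=\log T/(\log_3T)^{31}$ in Theorem 1.

The sum equals $\int_0^\infty N_F(1/2+\eta,T)\,d\eta$. The range $\eta<1/G_1$ contributes $O(T\log T/G_1)$. The range $\eta>1/G_0$ contributes $O(T)$, by Theorem 1 at $G_0$ and the absence of zeros far to the right. On the remaining range, integrating Theorem 1 gives
$$2KT\sqrt{\log G_1}+O(T)=2KT\sqrt{\log_2T}+O(T).\qquad∎$$

*Proof of Theorem 3.* Use Case II, with $\sigma-1/2$ in the interior of $[\eta_1,\eta_0-d]$. Put $\epsilon=\Lambda^5(\log T)^{-\sigma}$. At $\sigma$ and $\sigma\pm\epsilon$, the error in Proposition 4 is $O(\epsilon^2)$. Also $\log^3(1/\epsilon)\ll\Lambda$. By (13) and Lemma 14,
$$\frac1{\pm\epsilon}\int_\sigma^{\sigma\pm\epsilon}N_F(u,T)\,du=-\frac T{2\pi}\big(M'(\sigma)+\log n_0\big)+O(T\epsilon\Lambda).$$
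Since $\Lambda^6=(\log_2T)^{18}$, monotonicity gives the theorem with
$$c_F(\sigma)=-\frac{M'(\sigma)+\log n_0}{2\pi}.\qquad∎$$
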